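\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\e}{\varepsilon}
\newcommand{\Us}{{\mathcal U_\star}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Stable defects around a large spherical particle\\ in a nematic liquid crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stable equilibria of the Landau-de Gennes energy outside a spherical colloid particle with radial anchoring. We prove that their energy is bounded by a universal constant, independent of the correlation length $\xi$, and that every connected defect core has diameter at most of order $\xi$. No symmetry and no a priori energy bound are assumed. Hence a large particle carries no stable line defect of any shape. We then prove that the axially symmetric dipole, which has a single point defect, is unique and is a strict local minimizer of the limiting energy among all director fields. It is the limit of local minimizers of the Landau-de Gennes energy. This decides the stability of both classical configurations, the Saturn ring and the dipole, for large particles.
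\end{abstract}

\section{Introduction}

Nematic liquid crystals form both point defects and line defects. A sphere that aligns the molecules along its normals, placed in a uniform nematic, forces a defect to appear, but topology does not dictate which kind. Two patterns dominate the physics literature \cite{LPCS,Stark}: the \emph{dipole}, with one point defect near the particle, and the \emph{Saturn ring}, a disclination loop around its equator.

For large particles, both have been constructed by minimizing the energy in a class of symmetric maps: the dipole by Alama, Bronsard and Lamy \cite{ABL}, and the ring by Alama, Bronsard, Golovaty and Lamy \cite{ABGL}. These constructions give equilibria, but they do not tell whether the equilibria survive perturbations that break the symmetry. The stability of the ring is left open in \cite{ABGL}. Behind it lies a wider question: can any loop, link or network of disclinations be metastable around a large sphere? We show that none can, and that the dipole is stable.

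\subsection{Main results}

We use the setting of \cite{ABGL}. The nematic fills $\Omega=\{x\in\R^3\colon |x|>1\}$ and is described by a map $Q$ into the space $\mathcal S_0$ of symmetric traceless $3\times3$ matrices, with energy
\[
E_\xi(Q)=\int_\Omega |\nabla Q|^2+\frac1{\xi^2}f(Q),\qquad
f(Q)=-\frac12|Q|^2-\tr(Q^3)+\frac34|Q|^4+\frac29 .
\]
The potential is nonnegative and vanishes exactly on $\Us=\{u\otimes u-\frac13I\colon u\in\Sp^2\}$. The parameter $\xi$ is the ratio of the correlation length to the radius of the particle. The admissible class $\mathcal H_b$ consists of the maps of finite energy such that
\[
Q=Q_b:=x\otimes x-\tfrac13I\ \text{ on }\partial\Omega,\qquad
\int_\Omega\frac{|Q-Q_\infty|^2}{|x|^2}<\infty,\qquad Q_\infty=e_3\otimes e_3-\tfrac13I .
\]
A \emph{critical point} is a weak solution $Q\in\mathcal H_b$ of
\begin{equation}\label{eq:EL}
2\xi^2\Delta Q=\nabla f(Q)=(3|Q|^2-1)Q-3Q^2+|Q|^2I .
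\end{equation}
A solution of \eqref{eq:EL} is \emph{stable} if $\int 2|\nabla P|^2+\xi^{-2}D^2f(Q)[P,P]\geq0$ for all smooth compactly supported $P$. Local minimizers are stable.

\begin{theorem}\label{thm:stable}
Let $\xi\in(0,1]$ and let $Q$ be a stable critical point of $E_\xi$. Then we have:
\begin{itemize}
\item[(i)] \emph{energy bound:} $E_\xi(Q)\leq C$ for a universal constant $C$.
\item[(ii)] \emph{absence of line defects:} for every $\eta>0$, each connected component of $\{f(Q)\geq\eta\}$ has diameter at most $C_\eta\,\xi$, where $C_\eta$ depends only on $\eta$.
\end{itemize}
\end{theorem}

The only loops that can be stable are therefore as small as the core of a point defect. In particular the Saturn rings of \cite{ABGL}, whose energy diverges logarithmically, are unstable for small $\xi$.

Configurations of bounded energy are described, as $\xi\to0$, by director fields. We set $E(u)=\int_\Omega|\nabla u|^2$ and
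\[
\mathcal A=\Big\{u\in H^1_{loc}(\overline\Omega;\Sp^2)\colon u=x\text{ on }\partial\Omega,\quad E(u)+\int_\Omega\frac{|u-e_3|^2}{|x|^2}<\infty\Big\}.
\]
In cylindrical coordinates $(\rho,\varphi,z)$, let $\mathcal A_{ax}\subset\mathcal A$ consist of the maps of the form
\begin{equation}\label{eq:ax}
\sin\psi(\rho,z)\,e_\rho+\cos\psi(\rho,z)\,e_3 .
\end{equation}
By \cite{ABL}, minimizers of $E$ in $\mathcal A_{ax}$ exist and have exactly one singular point. We measure distances with the norm $\|v\|^2=\int_\Omega|v|^2|x|^{-4}$.

\begin{theorem}\label{thm:dipole}
The dipole has the following properties:
\begin{itemize}
\item[(i)] \emph{uniqueness:} $E$ has only one minimizer $n$ in $\mathcal A_{ax}$. We call its singular point $x_\star$.
\item[(ii)] \emph{local minimality:} there exists $\delta>0$ such that $E(u)>E(n)$ for every $u\in\mathcal A$ with $0<\|u-n\|\leq\delta$.
\item[(iii)] \emph{Landau-de Gennes dipoles:} for small $\xi$ there exist local minimizers $Q_\xi$ of $E_\xi$ in $(\mathcal H_b,\|\cdot\|)$ such that, with $Q_\star=n\otimes n-\frac13I$,
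\[
\int_\Omega|\nabla Q_\xi-\nabla Q_\star|^2+\frac1{\xi^2}f(Q_\xi)\longrightarrow0\qquad\text{as }\xi\to0,
\]
and $f(Q_\xi)\to0$ uniformly outside every neighborhood of $x_\star$.
\end{itemize}
\end{theorem}

\begin{remark}
The competitors in Theorem~\ref{thm:dipole} need not be symmetric, and they may move the defect or create new ones. We do not prove that $n$ is the global minimizer in $\mathcal A$, which remains open. The constants in both theorems come from compactness and are not explicit.
\end{remark}

The proof of Theorem~\ref{thm:stable} uses no description of the defects. We deform the domain by three vector fields that push the sphere towards one of its points. In the sum of their second variations the potential cancels exactly, and what remains shows that a stable configuration of large energy varies almost only in the radial direction. Blowing up, we would obtain a nontrivial stable solution of one variable. Rotations of the tensor values show that there is none.

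For Theorem~\ref{thm:dipole} the difficulty is that $n$ is not explicit and covers the whole sphere, so that the usual convexity arguments do not apply. The key is the pointwise inequality $|\nabla\psi|\geq\sin\psi/\rho$, which we obtain by comparing $n$ with all hedgehogs centered on the axis. It makes the linearized system cooperative in the critical Fourier mode. We then show that rotating the dipole around the particle generates a positive solution of that system.

\subsection{Background and related results}

For small particles, minimizers do have a Saturn ring \cite{ABL}. A magnetic field can also make the ring favorable \cite{ABL2,ACS}. Line defects of minimizers in bounded domains are described in \cite{Can}, and biaxial disclinations around a colloid are studied in \cite{HY}. On the stability of the ring around a large particle, the numerical evidence is mixed. A loss of metastability is reported for director models \cite{Stark}, while the ring persists in all simulations of \cite{ABGL}. Those simulations start from mirror symmetric data, a symmetry which the gradient flow preserves.

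Symmetry of global minimizers has recently been proved for planar skyrmions \cite{DMSS} and, with computer assistance, for unit $Q$-tensors in a ball \cite{DSZ}. Stable planar Ginzburg-Landau solutions are classified in \cite{LZ}. These results concern maps without singular points.

Several of our tools have a history. Summing second variations over a family of vector fields goes back to Lawson and Simons \cite{LS}. Inner variations were applied to the stability of Ginzburg-Landau solutions in \cite{Ser,Cheng}. Controlling part of the gradient by stability and the rest by compactness is the strategy of \cite{CFRS} for scalar equations. The cooperative structure of the first Fourier mode appears in Mironescu's work on the radial vortex \cite{Mir}. Near the defect we combine the degree with Hardy's inequality, as Bousquet and Lamy do for $x/|x|$ \cite{BL}. The passage from (ii) to (iii) in Theorem~\ref{thm:dipole} follows Kohn and Sternberg \cite{KS}.

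Sections~\ref{s:tan} and~\ref{s:total} contain the proof of Theorem~\ref{thm:stable}. Section~\ref{s:dipole} establishes the uniqueness and the pointwise properties of the dipole, and Section~\ref{s:local} its local minimality.

\section{Tangential energy bound}\label{s:tan}

In this section and the next, $Q$ is a critical point of $E_\xi$ with $\xi\leq1$, and we write $E$ for $E_\xi(Q)$. The nonlinearity in \eqref{eq:EL} is subcritical, so $Q$ is smooth in $\overline\Omega$. Since $\tr(Q^3)\leq|Q|^3/\sqrt6$, we have $Q\cdot\nabla f(Q)\geq0$ for $|Q|^2\geq2/3$. The maximum principle and elliptic estimates at scale $\xi$ then give
\begin{equation}\label{eq:bounds}
|Q|^2\leq\tfrac23,\qquad|\nabla^jQ|\leq C_j\,\xi^{-j}.
\end{equation}
With $r=|x|$, we split the energy density as $\mu=R+N+W$, where
\[
R=|\partial_rQ|^2,\qquad N=|\nabla Q|^2-|\partial_rQ|^2,\qquad W=\xi^{-2}f(Q).
\]
On $\partial\Omega$ we have $N=4$ and $W=0$. Let $G_{ij}=\partial_iQ\cdot\partial_jQ$. The stress tensor $T=\mu I-2G$ is integrable and divergence free. If $\chi(r)$ and $r\chi'(r)$ are bounded, it follows that
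\begin{equation}\label{eq:poh}
\begin{aligned}
\int_\Omega T:\nabla(\chi x)&=\int_\Omega(\chi-r\chi')R+(\chi+r\chi')N+(3\chi+r\chi')W\\
&=\chi(1)\int_{\partial\Omega}(R-4).
\end{aligned}
\end{equation}
The choice $\chi=1$ yields
\begin{equation}\label{eq:normal}
E\leq\int_{\partial\Omega}R\leq3E+16\pi,\qquad\text{and in particular}\quad E\leq C\xi^{-2}.
\end{equation}

\begin{proposition}\label{p:tan}
If $Q$ is stable, then $\int_\Omega N\leq C(1+E)^{3/4}$.
\end{proposition}

\begin{proof}
For $\e\in(0,1]$ and a unit vector $e$, let
\[
X_e(x)=\big(\e+(1-\e)r\big)\,e-\frac{(e\cdot x)\,x}{r}.
\]
On $\partial\Omega$ this field equals $e-(e\cdot x)x$ and is tangent. Let $X$ be $X_e$ multiplied by a cut-off function at a large scale $L$, and let $\Phi_t$ be its flow.

The flow changes the boundary values, and we restore them by a rotation. Write $\omega=x/r$, and fix a cut-off $\zeta(r)$ with $\zeta(1)=1$ and $\zeta=0$ for $r\geq2$. For small $t$, let $O_t(x)$ be the rotation of least angle that takes $\omega$ to $\Phi_{t\zeta(r)}(\omega)$. The maps $Q_t=(O_tQO_t^T)\circ\Phi_t^{-1}$ equal $Q_b$ on $\partial\Omega$ and $Q$ outside a bounded set. Since $Q$ is critical and stable, $E_\xi(Q_t)$ has a nonnegative second derivative at $t=0$.

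The potential is invariant under conjugation, so a change of variables gives
\[
E_\xi(Q_t)=\int_\Omega\Big(\big|(\nabla Q+[O_t^T\nabla O_t,Q])(\nabla\Phi_t)^{-1}\big|^2+W\Big)\det\nabla\Phi_t .
\]
The terms containing $\nabla O_t$ are supported in $\{r\leq2\}$ and are at most linear in $\nabla Q$. Expanding $\Phi_t=x+tX+\frac{t^2}2(X\cdot\nabla)X+O(t^3)$, we obtain
\begin{equation}\label{eq:second}
0\leq\int_\Omega\Big(\mathcal I(\nabla X)+T:\nabla\big((X\cdot\nabla)X\big)\Big)+C(1+E)^{1/2},
\end{equation}
where
\[
\mathcal I(M)=\mu\big((\tr M)^2-\tr(M^2)\big)-4(\tr M)\,G:M+4\,G:M^2+2\,G:MM^T .
\]
The gradients of $X$ and of $(X\cdot\nabla)X$ are bounded uniformly in $L$. By dominated convergence, \eqref{eq:second} holds for $X=X_e$.

We sum \eqref{eq:second} over $e=e_1,e_2,e_3$. The field $\sum_i(X_{e_i}\cdot\nabla)X_{e_i}$ is equivariant under rotations, so it has the form $\chi(r)x$. Tangency gives $\chi(1)=-\sum_i|X_{e_i}|^2=-2$. By \eqref{eq:poh} its contribution is that of the field $-2x$, namely $-2\int_\Omega(R+N+3W)$.

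The sum $\sum_i\mathcal I(\nabla X_{e_i})$ does not depend on the orthonormal basis. At a given point we use a basis $(\omega,\tau_1,\tau_2)$, for which
\[
\nabla X_\omega=\operatorname{diag}(-\e,-1,-1),\qquad
\nabla X_{\tau_j}=(1-\e)\,\tau_j\otimes\omega-\omega\otimes\tau_j .
\]
Therefore
\begin{align*}
\mathcal I(\nabla X_\omega)&=2(1-\e)^2R+(2+4\e)W,\\
\mathcal I(\nabla X_{\tau_1})+\mathcal I(\nabla X_{\tau_2})&=4\e R+2(1-\e)^2N+4(1-\e)W .
\end{align*}
When the three contributions are added, $W$ disappears and we are left with
\[
4\e\int_\Omega N\leq2\e^2\int_\Omega|\nabla Q|^2+C(1+E)^{1/2}.
\]
We conclude by choosing $\e=(1+E)^{-1/4}$.
\end{proof}

\section{Total energy bound}\label{s:total}

We now prove Theorem~\ref{thm:stable}. The argument has three parts:
\begin{itemize}
\item In \S~\ref{ss:1d} we classify stable solutions of one variable and use this to bound the potential energy.
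\item In \S~\ref{ss:radial} we exclude configurations whose energy is large and mostly radial.
\item In \S~\ref{ss:size} we deduce the bound on the size of the defects.
\end{itemize}
We use the nondegeneracy of the potential: $f(Q)$ is comparable to $\dist^2(Q,\Us)$ for $|Q|\leq1$. Consequently $D^2f\geq-C\sqrt f$ there, and $f\leq C|\nabla f|^2$ on $\{f\leq\eta_0\}$ for some $\eta_0>0$.

\subsection{One-dimensional solutions}\label{ss:1d}

\begin{lemma}\label{l:1d}
Let $Q$ be a stable solution of $2Q''=\nabla f(Q)$ with $|Q|^2\leq2/3$, either on $\R$, or on $[0,\infty)$ with $Q(0)\in\Us$. Then $Q$ is a constant in $\Us$.
\end{lemma}

\begin{proof}
We start with the whole line. For antisymmetric matrices $A_1,A_2$, the maps $P_j=[A_j,Q]$ are bounded solutions of the linearized equation. Their Wronskian
\[
w=P_1\cdot P_2'-P_2\cdot P_1'=\tr\big([A_1,A_2][Q,Q']\big)
\]
is constant. Stability, tested with $\zeta_1P_1+\zeta_2P_2$ for $\zeta_j\in C_c^\infty(\R)$, gives
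\[
0\leq\int|\zeta_1'P_1+\zeta_2'P_2|^2+w\int(\zeta_1'\zeta_2-\zeta_1\zeta_2').
\]
Replace $\zeta_j$ by $\zeta_j(\cdot/L)$ and let $L\to\infty$. The first integral tends to zero. The second does not change and can have either sign. Hence $w=0$. Commutators span the antisymmetric matrices, so $Q(0)$ and $Q'(0)$ commute. By uniqueness for the Cauchy problem, $Q=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$ in a fixed basis.

Let $\{i,j,k\}=\{1,2,3\}$. Perturbations of the entry $(i,j)$ show that the operator
\[
L_k=-2\frac{d^2}{dt^2}+3|Q|^2-1+3\lambda_k
\]
is nonnegative. By \eqref{eq:EL}, it annihilates $d_k=\lambda_i-\lambda_j$. Let $\zeta_L$ be a cut-off at scale $L$. The quadratic form of $L_k$ takes the same value $2\int(\zeta_L')^2d_k^2=O(1/L)$ at $\zeta_Ld_k$ and at $\zeta_L|d_k|$. By the Cauchy-Schwarz inequality for this form, $|d_k|$ is also a solution. So $d_k$ vanishes either nowhere or identically, and we may assume $\lambda_1\geq\lambda_2\geq\lambda_3$ on $\R$. Testing $L_3=L_1-3(\lambda_1-\lambda_3)$ with $\zeta_Ld_1$ gives
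\[
\int(\lambda_1-\lambda_3)(\lambda_2-\lambda_3)^2\leq0 .
\]
Thus $\lambda_2=\lambda_3$ and $Q=\lambda(e_1\otimes e_1-\frac13I)$ with $0\leq\lambda\leq1$. Now $2\lambda''=\lambda(\lambda-1)(2\lambda+1)\leq0$. A bounded concave function is constant, so $\lambda\equiv0$ or $\lambda\equiv1$. In the first case $L_k$ would not be nonnegative.

On the half-line, a sequence of translates of $Q$ converges to a stable solution on $\R$. The conserved quantity $|Q'|^2-f(Q)$ is therefore zero. Hence $Q'(0)=0$, and $Q$ is constant.
\end{proof}

\begin{lemma}\label{l:pot}
For every $\eta\in(0,\eta_0]$ there exist $C_\eta,\xi_\eta>0$ such that, if $Q$ is stable and $\xi\leq\xi_\eta$,
\[
\int_\Omega W\leq C\sqrt\eta\,E+C_\eta\int_\Omega N .
\]
\end{lemma}

\begin{proof}
We claim that there is $L=L(\eta)$ such that, for $\xi\leq L^{-2}$,
\begin{equation}\label{eq:core}
f(Q(x))\geq\eta\quad\Longrightarrow\quad\int_{\Omega\cap B_{L\xi}(x)}N\geq\frac\xi L .
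\end{equation}
Otherwise take counterexamples with $L\to\infty$ and rescale them by $\xi$ around $x$. By \eqref{eq:bounds}, a subsequence converges smoothly to a stable solution, either on $\R^3$ or on a half-space with boundary value in $\Us$. The limit depends on one variable, which is the normal variable in the second case, and $f\geq\eta$ at the origin. Wide cut-offs in the other two variables show that it is stable as a solution of one variable. This contradicts Lemma~\ref{l:1d}.

Integrating \eqref{eq:core} over $x$ gives $|\{f(Q)\geq\eta\}|\leq C_\eta\xi^2\int_\Omega N$. With \eqref{eq:bounds}, we get
\begin{equation}\label{eq:core2}
\int_{\{f(Q)\geq\eta\}}\mu\leq C_\eta\int_\Omega N .
\end{equation}
Next we integrate the identity $\Delta[f(Q)]=\sum_iD^2f(Q)[\partial_iQ,\partial_iQ]+|\nabla f(Q)|^2/(2\xi^2)$. The gradient of $f\circ Q$ vanishes on $\partial\Omega$ and is integrable, so there are no boundary terms. Hence
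\[
\int_{\{f(Q)<\eta\}}W\leq\frac C{\xi^2}\int_\Omega|\nabla f(Q)|^2\leq C\int_\Omega\sqrt{f(Q)}\,|\nabla Q|^2\leq C\sqrt\eta\,E+C\int_{\{f(Q)\geq\eta\}}\mu .
\]
Together with \eqref{eq:core2}, this proves the lemma.
\end{proof}

\subsection{Ruling out radial oscillations}\label{ss:radial}

We need the standard small energy regularity theorem \cite{CS,MZ,NZ}, in the following form. There exists $\e_0>0$ such that, if $Q_k$ solve \eqref{eq:EL} in a ball $B_{2\ell}$ with $\xi_k\to0$, $|Q_k|\leq1$ and energy at most $\e_0\ell$, then a subsequence converges in $C^1(B_\ell)$ to a harmonic map into $\Us$. The estimates of \cite{MZ,NZ} behind this statement use only the equation. Minimality serves there to make the energy small.

\begin{proof}[Proof of Part (i) of Theorem~\ref{thm:stable}]
Suppose that $Q_k$ are stable critical points with energies $E_k\to\infty$. We omit the index $k$ on the densities, and write $\mu(A)=\int_A\mu$. By \eqref{eq:normal}, $\xi_k\to0$. Proposition~\ref{p:tan} and Lemma~\ref{l:pot} show that $\nu=N+W$ satisfies
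\[
\nu(\Omega)=\e_k^2E_k\qquad\text{with }\e_k\to0 .
\]
Take in \eqref{eq:poh} a function with $\chi=1-r$ for $r\leq2$ and $\chi=1$ for $r\geq3$. Then $\chi(1)=0$, and $\chi-r\chi'=1$ outside $K=\{2\leq r\leq3\}$. It follows that $\mu(K)\geq E_k/C$ for large $k$.

We first choose a point at which to blow up. By the Besicovitch covering theorem, the points $x\in K$ such that $\nu(B_t(x))>\e_k\mu(B_t(x))$ for some $t\leq1$ form a set of $\mu$-measure at most $C\e_kE_k$. Let $\ell_k=E_k^{-1/4}$. The points $x\in K$ with $\mu(B_{\ell_k}(x))\leq\ell_k$ form a set of $\mu$-measure at most $C\ell_k^{-2}=CE_k^{1/2}$. Pick $x_k\in K$ outside both sets, and write $B_t=B_t(x_k)$. Since $Q_k$ is smooth, there is $t_k\in(0,\ell_k)$ with $\mu(B_{t_k})=t_k$.

Next we control the energy in larger balls. Use orthonormal coordinates $y=(y',y_3)$ centered at $x_k$, with third axis along $x_k$, and set $\nu'=\mu-|\partial_3Q_k|^2$. In $B_t$ we have $\nu'\leq2\nu+Ct^2\mu$. So for $t$ below a universal constant and $k$ large,
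\begin{equation}\label{eq:nuprime}
\nu'(B_t)\leq(2\e_k+Ct^2)\,\mu(B_t)\leq\tfrac14\mu(B_t).
\end{equation}
With $S=\operatorname{diag}(1,1,-1)$ we have $T:S\leq3\mu$ and
\[
y\cdot TSy=|y|^2|\partial_3Q_k|^2+(|y'|^2-y_3^2)\,\nu'-2|y'\cdot\nabla'Q_k|^2\geq|y|^2(\mu-2\nu').
\]
Let $m(t)=\mu(B_t)-2\nu'(B_t)$, which lies between $\frac12\mu(B_t)$ and $\mu(B_t)$. The divergence theorem for the field $TSy$ gives $t\,m'(t)\leq3\mu(B_t)\leq6m(t)$. Hence $\mu(B_{Lt_k})\leq2L^6t_k$ for each fixed $L\geq1$ and large $k$.

The maps $\widetilde Q_k(y)=Q_k(x_k+t_ky)$ are stable solutions with parameter $\tilde\xi_k=\xi_k/t_k$. This parameter is bounded, because $t_k=\mu(B_{t_k})\leq Ct_k^3\xi_k^{-2}$. Their energy densities $\tilde\mu_k$ are bounded in $L^1_{loc}(\R^3)$ and have mass one in the unit ball. By \eqref{eq:nuprime}, $\tilde\mu_k-|\partial_3\widetilde Q_k|^2\to0$ in $L^1_{loc}$. If $\tilde\xi_k$ has a positive limit along a subsequence, we obtain a stable solution of one variable with nonzero energy. This contradicts Lemma~\ref{l:1d}.

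So $\tilde\xi_k\to0$. The stress tensor of $\widetilde Q_k$ is $\tilde\mu_kS+o(1)$ in $L^1_{loc}$ and is divergence free. Every weak limit of $\tilde\mu_k$ thus has zero gradient, and equals $\frac3{4\pi}dy$. Small energy regularity now applies in all small balls. A subsequence converges in $C^1_{loc}(\R^3)$ to a nonconstant harmonic map $u\otimes u-\frac13I$ that depends only on $y_3$. This means that $u$ runs along a great circle at constant speed $\omega_0>0$.

Let $A$ be a smooth compactly supported field of antisymmetric matrices. Conjugating $\widetilde Q_k$ by $e^{tA}$ leaves the potential unchanged. The Dirichlet energy therefore has a nonnegative second derivative along this variation, and this property passes to the limit. Choose $A$ with $Au=\zeta b$, where $b$ is a unit normal to the plane of the great circle. We find $\int|\nabla\zeta|^2-\omega_0^2\zeta^2\geq0$ for all $\zeta\in C_c^\infty(\R^3)$, which is false.
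\end{proof}

\subsection{The size of the defects}\label{ss:size}

\begin{lemma}\label{l:mono}
Let $y\in\overline\Omega$ and $\Theta(t)=t^{-1}\mu(\Omega\cap B_t(y))$. For almost every $t\in(0,1)$,
\[
\Theta'(t)\geq\frac2{t^2}\int_{\Omega\cap B_t(y)}W-C(1+E).
\]
\end{lemma}

\begin{proof}
Since $\tr T=\mu+2W$, the divergence theorem for the field $T(x-y)$ gives
\[
t^2\Theta'(t)\geq2\int_{\Omega\cap B_t(y)}W+\int_{\partial\Omega\cap B_t(y)}x\cdot T(x-y).
\]
On $\partial\Omega\cap B_t(y)$ we have $-t\leq x\cdot(x-y)\leq t^2/2$, because $|y|\geq1$. Hence
\[
x\cdot T(x-y)\geq x\cdot(x-y)\,(4-R)-4t\sqrt R\geq-4t-\tfrac12t^2R-4t\sqrt R .
\]
This set has area at most $Ct^2$, so the lemma follows from \eqref{eq:normal} and the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Part (ii) of Theorem~\ref{thm:stable}]
Let $y$ lie in a component of $\{f(Q)\geq\eta\}$ of diameter larger than $2\ell$, where $\ell\geq\xi$. The component meets every sphere $\partial B_t(y)$ with $t\leq\ell$. By \eqref{eq:bounds}, each of its points is the center of a ball of radius $c_\eta\xi$, contained in $\Omega$, in which $f(Q)\geq\eta/2$. Therefore
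\[
\int_{\Omega\cap B_t(y)}W\geq c'_\eta\,t\qquad\text{for }\xi\leq t\leq\ell .
\]
Part (i) gives $\ell\leq C_\eta$. Integrating the inequality of Lemma~\ref{l:mono} over $(0,1)$ gives $\ln(\min(\ell,1)/\xi)\leq C_\eta$. These two bounds imply $\ell\leq C_\eta\xi$, with a larger constant.
\end{proof}

\section{Dipole configuration}\label{s:dipole}

From now on $E$ is the Dirichlet energy, and $n$ is a minimizer of $E$ in $\mathcal A_{ax}$. Let $\theta\in[0,\pi]$ be the angle between $x$ and $e_3$. We identify axially symmetric functions with functions on
\[
D=\{(\rho,z)\colon\rho>0,\ \rho^2+z^2>1\},
\]
but integrals and differential operators remain those of $\R^3$. We call $\Gamma$ the half-circle in $\partial D$. The following facts are known.

\begin{itemize}
\item[(D1)] The map $n$ is analytic in $\overline\Omega$ except at one point $x_\star$ of the axis, with $|x_\star|>1$ \cite[\S4]{ABL}.
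\item[(D2)] At infinity, $|n-e_3|+r|\nabla n|+r^2|\nabla^2n|=O(r^{-2})$. This follows from the expansion in \cite[Theorem~1.1 and Remark~2.3]{ABLV}, whose term of order $1/r$ vanishes by symmetry, and from elliptic estimates. Since $n=\pm e_3$ on the axis, we must have $x_\star=-r_0e_3$ with $r_0>1$.
\item[(D3)] As $t\to0$, the maps $n(x_\star+ty)$ converge to $(y_1,y_2,-y_3)/|y|$, smoothly on compact subsets of $\R^3\setminus\{0\}$. This is the description of the singularities of axially symmetric minimizers in \cite{HKL}.
\end{itemize}

Replacing $n\cdot e_\rho$ by its absolute value does not change the energy. By analyticity and the strong maximum principle, we may thus write $n$ as in \eqref{eq:ax} with $0<\psi<\pi$ in $D$. We set
\[
c=\cos\psi,\qquad s=\frac{\sin\psi}\rho,\qquad h=\ln\tan\frac\psi2 .
\]
Then $|\nabla n|^2=|\nabla\psi|^2+s^2$, $\psi=\theta$ on $\Gamma$, and
\begin{equation}\label{eq:psi}
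\Delta\psi=\frac{\sin\psi\cos\psi}{\rho^2},\qquad\text{equivalently}\qquad\Delta h+c\Big(|\nabla h|^2-\frac1{\rho^2}\Big)=0 .
\end{equation}

The function $s$ is smooth away from $x_\star$. Viewed as a function on $\R^4\times\R$ that is radial in the first factor, it solves $\Delta_{\R^5}s+|\nabla n|^2s=0$, so it is positive on the axis too. Since $e^h=\rho s/(1+c)=(1-c)/(\rho s)$, the function $h\mp\ln\rho$ is smooth near the points of the axis where $n=\pm e_3$. Let $d=|x-x_\star|$, and let $\vartheta$ be the angle between $x-x_\star$ and $-e_3$. The same formulas and (D3) give
\begin{equation}\label{eq:wstar}
h=\ln\tan\frac\vartheta2+w_\star,\qquad d^j|\nabla^jw_\star|\to0\ \text{ as }d\to0,\quad j=0,1,2,
\end{equation}
where $w_\star$ is smooth in a punctured neighborhood of $x_\star$.

\subsection{Uniqueness and monotonicity}

The next lemma contains part (i) of Theorem~\ref{thm:dipole}.

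\begin{lemma}\label{l:unique}
The minimizer $n$ is unique. Moreover $\psi<\theta$ in $D$, and $g:=-r\partial_r\psi$ is positive in $\overline\Omega\cap\{\rho>0\}$.
\end{lemma}

\begin{proof}
Replacing two angle functions by their maximum and their minimum preserves the sum of the energies. By (D2), $\psi\leq C\rho/r^3$ at infinity, so the set $\{\psi>\theta\}$ is bounded. The function $\min(\psi,\theta)$ competes with $\psi$. Hence $\max(\psi,\theta)$, extended by $\theta$ inside the particle, has no more energy than $\theta$ in a large ball. But $x/|x|$ is the unique minimizer in a ball for its boundary values \cite[Theorem~7.1]{BCL}. So $\psi\leq\theta$. Both functions solve \eqref{eq:psi}. The strong maximum principle and Hopf's lemma give $\psi<\theta$ in $D$, and $g>0$ on $\Gamma\cap\{\rho>0\}$.

Let $\psi_1,\psi_2$ be two minimizers and $\lambda>1$. The function $\psi_1^\lambda(x)=\psi_1(\lambda x)$ is minimizing for its own boundary values, which are smaller than $\theta$. Therefore $\max(\psi_1^\lambda,\psi_2)$ is a minimizer in $\mathcal A_{ax}$. It coincides with $\psi_2$ on an open set, hence everywhere by analyticity. So $\psi_1^\lambda\leq\psi_2$. Letting $\lambda\to1$ and exchanging the roles gives uniqueness, and taking $\psi_1=\psi_2$ gives $g\geq0$. By scale invariance,
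\begin{equation}\label{eq:g}
-\Delta g+\frac{\cos2\psi}{\rho^2}\,g=0,
\end{equation}
and so $g>0$ in $D$.
\end{proof}

\subsection{A lower bound on the gradient}

\begin{proposition}\label{p:kappa}
The function $\kappa=|\nabla\psi|^2-s^2$ is positive in $D$ outside a countable set.
\end{proposition}

\begin{proof}
We have $\kappa=\sin^2\psi\,(|\nabla h|^2-\rho^{-2})$, and $\kappa=g^2>0$ on $\Gamma\cap\{\rho>0\}$. A countable set does not disconnect $D$, so it suffices to show that $\kappa$ has countably many zeros. We compare $h$ with the functions
\[
h_0=\pm\operatorname{arsinh}\frac{z-z_0}\rho\quad(z_0\in\R),\qquad h_0=\pm\ln\rho .
\]
They satisfy $\Delta h_0=0$ and $|\nabla h_0|=1/\rho$, and at each point of $D$ their gradients take every direction. Thus every zero of $\kappa$ is a critical point of some $w=h-h_0$. By \eqref{eq:psi},
\begin{equation}\label{eq:w}
\Delta w+c\,\nabla(h+h_0)\cdot\nabla w=0\qquad\text{in }D .
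\end{equation}
The function $w$ is analytic and nonconstant. At a critical point $y_0\in D$, the leading term of $w-w(y_0)$ is a harmonic polynomial in two variables, of degree at least two. In particular critical points are isolated. It is therefore enough to show that $w$ has no critical point when $h_0$ belongs to the first family and $z_0\notin\{-r_0,-1,1\}$.

Let $\widehat D=\overline D\cup\{\infty\}$, which is a closed topological disc. We check that $w$ extends to a continuous map $\widehat D\to[-\infty,\infty]$. On the axis, away from the heights $-r_0$ and $z_0$, each of $h$ and $h_0$ is $\pm\ln\rho$ plus a smooth function. Near $x_\star$ we use \eqref{eq:wstar} and the inequalities $\rho/(2d)\leq\tan(\vartheta/2)\leq2d/\rho$. They show that $w$ tends to the infinite value that it takes on one side of $x_\star$. The same argument applies at height $z_0$. At infinity, $e^h\leq C\rho/r^3$ and $e^{h_0}\geq\rho/(Cr)$, so $w\to-\infty$.

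Let $I_\pm=\{w=\pm\infty\}$. Near a point of the axis where $w$ is finite, the drift in \eqref{eq:w} is $2e_\rho/\rho+O(1)$. There \eqref{eq:w} is Laplace's equation in $\R^5$ with a bounded drift. By the strong maximum principle, all local maxima of $w$ in $\widehat D$ lie in $\Gamma\cup I_+$, and all local minima in $\Gamma\cup I_-$. Along $\Gamma$ we have $\partial_\theta h=1/\rho\geq\partial_\theta h_0$, so $w$ is nondecreasing from the north pole to the south pole. Consequently, for any $t\in\R$:
\begin{itemize}
\item every component of $\{w>t\}\subset\widehat D$ contains the south pole or meets $I_+$;
\item every component of $\{w<t\}\subset\widehat D$ contains the north pole or meets $I_-$.
\end{itemize}
The set $I_+$ is the closure of the part of the segment $\{\rho=0,\,-r_0<z<-1\}$ on which $h_0=-\infty$. If it is empty or contains the south pole, then $\{w>t\}$ is connected. Otherwise $-r_0<z_0<-1$, and $h_0=-\infty$ on the axis below $z_0$. In that case $I_-$ is the half-axis $\{1\leq z\leq\infty\}$, and $\{w<t\}$ is connected. The connected set remains connected after intersection with the open disc $D$.

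Suppose now that $y_0\in D$ is a critical point, and take $t=w(y_0)$. At least four sectors meet at $y_0$, with alternating signs of $w-t$. Assume that $\{w>t\}\cap D$ is connected, the other case being symmetric. Joining two positive sectors, we obtain a Jordan curve in $D$ through $y_0$, on which $w\geq t$, and which encloses a point where $w<t$. This contradicts the minimum principle for \eqref{eq:w}.
\end{proof}

\subsection{The sign of the rotation mode}

Let $e_\psi=\cos\psi\,e_\rho-\sin\psi\,e_3$. For a tangent field $\phi=\alpha e_\psi+\beta e_\varphi$, a direct computation gives
\begin{equation}\label{eq:density}
\begin{aligned}
|\nabla\phi|^2-|\nabla n|^2|\phi|^2={}&|\nabla_{\rho,z}\alpha|^2+|\nabla_{\rho,z}\beta|^2
+\frac{(\partial_\varphi\alpha-c\beta)^2+(\partial_\varphi\beta+c\alpha)^2}{\rho^2}\\
&-s^2(\alpha^2+\beta^2)-\kappa\beta^2 .
\end{aligned}
\end{equation}
This is the density of the second variation of $E$. Consider the fields
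\begin{equation}\label{eq:mode}
\phi=A(\rho,z)\cos k\varphi\;e_\psi-B(\rho,z)\sin k\varphi\;e_\varphi,\qquad k\geq1 .
\end{equation}
For $k=1$, set $P_\pm=B\pm A$. The average of \eqref{eq:density} over $\varphi$ is then one quarter of
\begin{equation}\label{eq:form1}
\sum_\pm\big(|\nabla P_\pm|^2+U_\pm P_\pm^2\big)-\frac\kappa2(P_++P_-)^2,\qquad U_\pm=\frac{2c(c\mp1)}{\rho^2}.
\end{equation}
Solutions of the linearized harmonic map equation in this mode therefore satisfy
\begin{equation}\label{eq:system}
-\Delta P_\pm+U_\pm P_\pm=\kappa B\qquad\text{in }D .
\end{equation}
The symmetries provide two of them. The translation $\partial_1n$ has $(A,B)=(\partial_\rho\psi,s)$. The rotation
\[
V=e_2\times n-(e_2\times x)\cdot\nabla n
\]
vanishes on $\partial\Omega$ and has
\[
A=1-\partial_\theta\psi,\qquad B=b:=c-zs=\frac{\sin(\theta-\psi)}{\sin\theta}.
\]
By Lemma~\ref{l:unique}, $b>0$ in $D$.

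\begin{proposition}\label{p:sign}
The functions $p_\pm=b\pm(1-\partial_\theta\psi)$ are positive in $D$. None of $p_+$, $p_-$ and $g$ belongs to $L^6$ near $x_\star$.
\end{proposition}

\begin{proof}
We first look near $x_\star$. Since $w_\star$ is smooth and axially symmetric, \eqref{eq:wstar} gives $\rho\,\partial_\rho w_\star=o(\sin^2\vartheta)$. Hence
\[
s\pm\partial_\rho\psi=s\,(1\pm\rho\,\partial_\rho h)=\frac{1\pm\cos\vartheta}d\,(1+o(1)),\qquad
\partial_z\psi=\frac{\sin\vartheta}d\,(1+o(1)).
\]
We have $p_\pm=c\pm1-z(s\pm\partial_\rho\psi)\pm\rho\,\partial_z\psi$ and $1\pm c=O(1\pm\cos\vartheta)$. It follows that
\[
p_\pm=r_0\frac{1\pm\cos\vartheta}d\,(1+o(1)),\qquad g=r_0\frac{\sin\vartheta}d\,(1+o(1)).
\]
This proves the second assertion. It also shows that $p_+$, $p_-$ and $q:=s-\partial_\rho\psi$ are positive in $D$ near $x_\star$. With (D2), we see that their negative parts are bounded and are $O(r^{-2})$ at infinity. On $\Gamma\cap\{\rho>0\}$ we have $p_\pm=0$ and $q=1-\cos\theta+g\sin\theta>0$.

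Let $(F,U)$ be one of the pairs $(p_+,U_+)$, $(q,U_-)$, $(p_-,U_-)$. By \eqref{eq:system} and Proposition~\ref{p:kappa}, $-\Delta F+UF\geq0$. Suppose that a vector field $Z$, smooth off the axis, satisfies
\begin{equation}\label{eq:riccati}
\dv Z+|Z|^2<U\qquad\text{a.e. in }\{F<0\}.
\end{equation}
Let $\zeta$ have bounded support and vanish near the axis. Testing with $\zeta^2F^-$, and expanding $\int|\nabla(\zeta F^-)-Z\zeta F^-|^2\geq0$, we get
\[
\int(U-\dv Z-|Z|^2)(\zeta F^-)^2\leq\int|\nabla(\zeta F^-)|^2+U(\zeta F^-)^2\leq\int|\nabla\zeta|^2(F^-)^2 .
\]
The axis has zero capacity, and $F^-$ is bounded and decays. So we can let $\zeta\to1$ in such a way that the right-hand side tends to zero. Thus $F\geq0$, and $F>0$ in $D$ by the strong maximum principle. It remains to find $Z$ in each case. We use that $e_\theta/\rho$ and $e_\rho/\rho$ are divergence free.

On $\{p_+<0\}$ we have
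\[
\partial_\theta\psi>1+b=\frac{\sin\theta+\sin(\theta-\psi)}{\sin\theta}\geq\frac{\sin\psi}{\sin\theta}=rs .
\]
So $Z=-(1-c)e_\theta/\rho$ satisfies there
\[
\dv Z+|Z|^2=-\frac{s\,\partial_\theta\psi}r+\frac{(1-c)^2}{\rho^2}<\frac{(1-c)^2-(1-c^2)}{\rho^2}=U_+ .
\]
On $\{q<0\}$ we have $\partial_\rho\psi>s$. So $Z=(1+c)e_\rho/\rho$ satisfies there
\[
\dv Z+|Z|^2=-s\,\partial_\rho\psi+\frac{(1+c)^2}{\rho^2}<\frac{(1+c)^2-(1-c^2)}{\rho^2}=U_- .
\]
Hence $p_+>0$ and $q>0$. For $p_-$ we take $Z=\nabla q/q$. By \eqref{eq:system}, $\dv Z+|Z|^2=U_--\kappa s/q$, which gives \eqref{eq:riccati}.
\end{proof}

\section{Local minimality}\label{s:local}

In this section we prove parts (ii) and (iii) of Theorem~\ref{thm:dipole}. Moving the defect is not a variation of finite Dirichlet energy. We will bring the defect of a competitor back to $x_\star$ by a rotation and a radial stretching. The rotation tilts the far field, so we work in the space
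\[
\mathcal X=\{v\in H^1_{loc}(\overline\Omega;\R^3)\colon\nabla v\in L^2(\Omega),\ v=0\text{ on }\partial\Omega\}.
\]
Every $v\in\mathcal X$ has a value $v_\infty$ at infinity, with $|v_\infty|^2+\int_\Omega r^{-2}|v-v_\infty|^2\leq C\int_\Omega|\nabla v|^2$. By (D2), (D3) and Hardy's inequality, the form
\[
\mathcal L[v]=\int_\Omega|\nabla v|^2-|\nabla n|^2|v|^2
\]
is continuous on $\mathcal X$.

\subsection{The second variation}

Fix a smooth $\chi(r)$ that vanishes near $r=1$ and equals $1$ for $r\geq(1+r_0)/2$. For small $\tau$, let $\Psi_\tau(x)=(1+\tau\chi(r))x$. Suppose that $u$ is $\Sp^2$-valued and that $v=u\circ\Psi_\tau-n$ belongs to $\mathcal X$. A change of variables gives
\[
E(u)=\int_\Omega\sigma_\tau\big(\nabla(n+v),\nabla(n+v)\big),\qquad\sigma_\tau=I+\tau\sigma'+\tau^2\sigma''+O(\tau^3),
\]
with bounded symmetric coefficients $\sigma',\sigma''$. The minimality of $n$ in $\mathcal A_{ax}$ gives $\int\sigma'(\nabla n,\nabla n)=0$. We may test the equation $-\Delta n=|\nabla n|^2n$ with $v$, since by (D2) there is no flux at infinity. As $2n\cdot v=-|v|^2$, we obtain
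\begin{equation}\label{eq:expansion}
\begin{aligned}
E(u)-E(n)&=\mathcal Q(\tau,v)+O\big(|\tau|(\tau^2+\|\nabla v\|_{L^2}^2)\big),\\
\mathcal Q(\tau,v)&:=\mathcal L[v]+2\tau\int_\Omega\sigma'(\nabla n,\nabla v)+\tau^2\int_\Omega\sigma''(\nabla n,\nabla n).
\end{aligned}
\end{equation}

\begin{proposition}\label{p:positive}
If $(\tau,\phi)\in\R\times\mathcal X$ is nonzero and $\phi\cdot n=0$, then $\mathcal Q(\tau,\phi)>0$.
\end{proposition}

\begin{proof}
Expand the components of $\phi$ in Fourier series in $\varphi$. This writes $\phi$ as a sum of fields $A(\rho,z)e_\psi$ and $B(\rho,z)e_\varphi$, of fields \eqref{eq:mode}, and of their rotations by the angle $\pi/(2k)$. The form $\mathcal Q$ is invariant under rotations about the axis and under the reflection $x_2\mapsto-x_2$. So these components are orthogonal for $\mathcal Q$, and $\tau$ interacts only with $Ae_\psi$. We treat them one at a time.

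Within each component, the fields with coefficients in $C_c^\infty(D)$ are dense among those with $\phi_\infty=0$. This follows by truncation and cut-off, because the axis has zero capacity. Only the mode $k=1$ can have $\phi_\infty\neq0$.

\emph{The component $Ae_\psi$.} For $A\in C_c^\infty(D)$, let $n_t$ be the map with angle $\psi_t=(\psi+tA)\circ\Psi_{t\tau}^{-1}$. By \eqref{eq:expansion}, $E(n_t)=E(n)+t^2\mathcal Q(\tau,Ae_\psi)+O(t^3)$. Near its singular point and near infinity, $n_t$ is a dilate of $n$. The flux of the stress tensor of $n$ through small spheres around $x_\star$ vanishes by (D3), and there is no contribution from infinity by (D2). Hence the first variation has no boundary terms:
\[
\frac d{dt}E(n_t)=2\int_\Omega\Big(-\Delta\psi_t+\frac{\sin\psi_t\cos\psi_t}{\rho^2}\Big)\partial_t\psi_t .
\]
The integrand vanishes near $x_\star$ and near infinity. At $t=0$ we have $\partial_t\psi_t=g\gamma$ with $\gamma=\tau\chi+A/g$. Differentiating once more and using \eqref{eq:g}, we find
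\[
\mathcal Q(\tau,Ae_\psi)=-\int_\Omega\gamma\dv(g^2\nabla\gamma)=\int_\Omega g^2|\nabla\gamma|^2 .
\]
For general $A$, the left-hand side is at least the right-hand side, by density and Fatou's lemma. If it vanishes, then $\gamma$ is constant, and $\gamma=0$ by the boundary condition. So $A=-\tau\chi g$. Since $A\in L^6_{loc}$, Proposition~\ref{p:sign} forces $\tau=0$ and $A=0$.

\emph{The component $Be_\varphi$.} Here $\mathcal L=\int|\nabla B|^2+(c^2/\rho^2-|\nabla\psi|^2)B^2$, and $\sin\psi$ is a positive solution of the associated equation. In the same way, $\mathcal L\geq\int\sin^2\psi\,|\nabla(B/\sin\psi)|^2$. By the boundary condition, this vanishes only for $B=0$.

\emph{The mode $k=1$.} Write $P_\pm=\gamma_\pm p_\pm$. By \eqref{eq:system}, the expression \eqref{eq:form1} equals
\[
\sum_\pm p_\pm^2|\nabla\gamma_\pm|^2+\frac\kappa2\,p_+p_-(\gamma_+-\gamma_-)^2+\sum_\pm\dv\big(\gamma_\pm^2p_\pm\nabla p_\pm\big).
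\]
Let $\zeta(r)$ vanish for $r\leq2r_0$ and equal $1$ near infinity. Since $V\to e_1$ at infinity, a dense set of fields in this mode is obtained by adding multiples of $\zeta V$ to fields with coefficients in $C_c^\infty(D)$. For these, the field under the divergence is bounded, vanishes near $\partial\Omega$ and $x_\star$, and is $O(r^{-3})$ by (D2). Its divergence has integral zero. By Propositions~\ref{p:kappa} and~\ref{p:sign}, density and Fatou's lemma,
\[
4\,\mathcal L[\phi]\geq\sum_\pm\int_\Omega p_\pm^2|\nabla\gamma_\pm|^2 .
\]
If $\mathcal L[\phi]=0$, then $P_\pm$ are constant multiples of $p_\pm$. They belong to $L^6_{loc}$, so they vanish.

\emph{The modes $k\geq2$.} For the same coefficients $A,B\in C_c^\infty(D)$, the average of \eqref{eq:density} in mode $k$ exceeds that in mode $1$ by
\[
\frac{(k^2-1)(A^2+B^2)-4(k-1)cAB}{2\rho^2}\geq\frac{(k-1)^2(A^2+B^2)}{2\rho^2}.
\]
Positivity follows from the previous case, again by density.
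\end{proof}

\subsection{Director fields close to the dipole}

We begin with competitors that have only one defect near $x_\star$.

\begin{lemma}\label{l:one}
Let $u_k\in\mathcal A$ satisfy $E(u_k)\leq E(n)$ and $\|u_k-n\|\to0$. Assume that, in a fixed ball around $x_\star$, the map $u_k$ is continuous except at one point $x_k$, that its degree around $x_k$ is nonzero, and that $x_k\to x_\star$. Then $u_k=n$ for large $k$.
\end{lemma}

\begin{proof}
Weak convergence and the energy bound imply $\nabla u_k\to\nabla n$ in $L^2$. Choose rotations $O_k\to I$ and numbers $\tau_k\to0$ with $O_kx_k=(1+\tau_k)x_\star$. Set
\[
v_k=O_ku_k\big(O_k^T\Psi_{\tau_k}(\cdot)\big)-n\in\mathcal X,\qquad t_k^2=\tau_k^2+\|\nabla v_k\|_{L^2}^2\to0 .
\]
If $t_k=0$, the far field condition gives $O_ke_3=e_3$, and so $u_k=n$. Suppose that $t_k>0$ along a subsequence. We may assume that $\tau_k/t_k\to\tau$ and that $\phi_k=v_k/t_k\rightharpoonup\phi$ in $\mathcal X$. From $2n\cdot\phi_k=-t_k|\phi_k|^2$ we get $n\cdot\phi=0$. By \eqref{eq:expansion},
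\begin{equation}\label{eq:limsup}
\limsup_{k\to\infty}\mathcal Q(\tau_k/t_k,\phi_k)\leq0 .
\end{equation}

The potential $|\nabla n|^2$ is not compact at $x_\star$, and there we use the degree, as in \cite[Lemma~2.1]{BL}. If $\mathrm{id}+w\colon\Sp^2\to\Sp^2$ has nonzero degree, then
\[
0\leq\int_{\Sp^2}|\nabla(\mathrm{id}+w)|^2-8\pi=\int_{\Sp^2}|\nabla w|^2-2|w|^2 .
\]
By (D3), for small $d$ the map $\omega\mapsto n(x_\star+d\omega)$ is a diffeomorphism of $\Sp^2$ that is $C^1$-close to an isometry. We compose $n+v_k$ with its inverse and apply this inequality. For small $\e$, independent of $k$, it follows that the angular part of $\int_{B_\e}|\nabla\phi_k|^2$ is at least $1.95\int_{B_\e}d^{-2}|\phi_k|^2$, where $B_\e=B_\e(x_\star)$. By Hardy's inequality, the radial part is at least $\frac14\int_{B_\e}d^{-2}|\phi_k|^2-\frac1{2\e}\int_{\partial B_\e}|\phi_k|^2$. Since $|\nabla n|^2\leq2.1\,d^{-2}$ in $B_\e$, we conclude that
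\begin{equation}\label{eq:garding}
\int_{B_\e}|\nabla\phi_k|^2-|\nabla n|^2|\phi_k|^2\geq\frac1{22}\int_{B_\e}|\nabla\phi_k|^2-\frac1{2\e}\int_{\partial B_\e}|\phi_k|^2 .
\end{equation}

The integrals $\int_{\partial B_\e}|\phi_k|^2$ and $\int_{\Omega\setminus B_\e}|\nabla n|^2|\phi_k|^2$ converge to those of $\phi$, by compact embeddings and (D2). Hence
\[
\liminf_{k\to\infty}\mathcal L[\phi_k]\geq\int_{\Omega\setminus B_\e}\big(|\nabla\phi|^2-|\nabla n|^2|\phi|^2\big)-\frac1{2\e}\int_{\partial B_\e}|\phi|^2 .
\]
Since $\phi/d\in L^2_{loc}$, the last term tends to zero along a sequence $\e\to0$. With \eqref{eq:limsup} we obtain $\mathcal Q(\tau,\phi)\leq0$, so $(\tau,\phi)=0$ by Proposition~\ref{p:positive}. But then $\|\nabla\phi_k\|_{L^2}\to1$, and \eqref{eq:garding} gives $\liminf\mathcal Q(\tau_k/t_k,\phi_k)\geq1/22$. This contradicts \eqref{eq:limsup}.
\end{proof}

To remove the assumption on the defects we use the regularity theory of minimizing harmonic maps \cite{SU}, together with two results on minimizers from a three-dimensional ball into $\Sp^2$:
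\begin{itemize}
\item if the boundary datum is close enough to the identity in the Lipschitz norm, every minimizer has exactly one singular point \cite{HL};
\item the distance from a singular point to any other is at least a universal multiple of its distance to the boundary \cite[Theorem~2.1]{AL}.
\end{itemize}

\begin{proof}[Proof of Part (ii) of Theorem~\ref{thm:dipole}]
We first show that, in some ball $B$ centered at $x_\star$, the map $n$ is the unique minimizer for its boundary values. Otherwise there are balls shrinking to $x_\star$ in which we can replace $n$ by a different map that is minimizing. Call the resulting maps $u_k$. By (D3), the rescaled boundary values converge smoothly to a reflection. So by \cite{HL}, $u_k$ has exactly one singular point for large $k$, and its degree is $-1$. Lemma~\ref{l:one} gives $u_k=n$, a contradiction.

Now let $u_k\in\mathcal A$ be any sequence with $E(u_k)\leq E(n)$ and $\|u_k-n\|\to0$. We must show that $u_k=n$ for large $k$. As before, $\nabla u_k\to\nabla n$ in $L^2$. Let $u_k'$ be obtained by replacing $u_k$ in $B$ by a minimizer with the same trace. Any weak limit of $u_k'$ has the trace of $n$ on $\partial B$ and no more energy than $n$ in $B$. By uniqueness, $u_k'\to n$ strongly in $H^1(B)$.

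By small energy regularity, the convergence is locally uniform in $B\setminus\{x_\star\}$, and the singular points of $u_k'$ in the concentric ball of half the radius tend to $x_\star$. For large $k$ there is at most one of them, by \cite{AL}. The degree on the boundary of that smaller ball is $-1$, so there is exactly one. Lemma~\ref{l:one} gives $u_k'=n$. Thus $u_k=n$ outside $B$. Since $E(u_k)\leq E(n)$, uniqueness in $B$ gives $u_k=n$.
\end{proof}

\subsection{Return to the Landau-de Gennes energy}

\begin{proof}[Proof of Part (iii) of Theorem~\ref{thm:dipole}]
Since $\Omega$ is simply connected, a $\Us$-valued map $Q\in\mathcal H_b$ can be written as $Q=u\otimes u-\frac13I$, with $u=x$ on $\partial\Omega$ and $|\nabla Q|^2=2|\nabla u|^2$ \cite{BZ}. Moreover $u_\infty=\pm e_3$ and $\int_\Omega r^{-2}|u-u_\infty|^2\leq CE(u)$.

Suppose that such maps satisfy $\|Q_k-Q_\star\|\to0$ and $E(u_k)\leq E(n)$. Any weak limit of $u_k$ is a lifting of $Q_\star$ with the boundary values of $n$, so it equals $n$. The last inequality then excludes the value $-e_3$ at infinity for large $k$. By part (ii), $u_k=n$ for large $k$. Hence there is $\delta'>0$ such that $Q_\star$ is the only $\Us$-valued map in
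\[
\mathcal K=\{Q\in\mathcal H_b\colon\|Q-Q_\star\|\leq\delta'\}
\]
with Dirichlet energy at most $2E(n)$.

By the direct method, $E_\xi$ has a minimizer $Q_\xi$ in $\mathcal K$, and $E_\xi(Q_\xi)\leq E_\xi(Q_\star)=2E(n)$. Every weak limit as $\xi\to0$ is $\Us$-valued and lies in $\mathcal K$, so it equals $Q_\star$. The energy bound then gives $\nabla Q_\xi\to\nabla Q_\star$ in $L^2$ and $\xi^{-2}\int_\Omega f(Q_\xi)\to0$. In particular $\|Q_\xi-Q_\star\|<\delta'$ for small $\xi$, so $Q_\xi$ is a local minimizer.

Finally, suppose that $f(Q_\xi(y_\xi))\geq\eta$ along a sequence $\xi\to0$, at points $y_\xi$ that stay away from $x_\star$. By \eqref{eq:bounds}, the function $\Theta$ of Lemma~\ref{l:mono}, centered at $y_\xi$, satisfies $\Theta(\xi)\geq c_\eta$. So $\Theta(t)\geq c_\eta-Ct$ for $t\in(\xi,1)$. On the other hand, the energy densities converge in $L^1(\Omega)$ to $|\nabla Q_\star|^2$, which is bounded away from $x_\star$. Thus $\Theta(t)\leq Ct^2+o(1)$ for small fixed $t$, a contradiction.
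\end{proof}

\end{document}
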